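\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\M}{\mathcal{M}}
\begin{document}

\title{High ground-state energies in the Sherrington-Kirkpatrick model:\\ speed $N^2$ and exponent $12/5$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In rare samples of the Sherrington-Kirkpatrick model with $N$ Ising spins, the ground-state energy density exceeds its typical value by a fixed amount $\Delta$. We prove that the probability of such samples decays exponentially in $N^2$, with a rate that lies between two constant multiples of $\Delta^{12/5}$ when $\Delta$ is small. The same holds for the free energy throughout the spin-glass phase. Both exponents were predicted by Parisi and Rizzo. The main step shows that, at large $N$, the spin correlations respond only to the rotation-covariant part of a Lipschitz deformation of the couplings. This reduces the problem to the edge of the spectrum of the coupling matrix.
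\end{abstract}

\section{Introduction}
\label{sec:intro}

The energy density of a large disordered system is nearly the same for almost all realizations of the disorder. The exceptional realizations are the subject of large deviations theory, and in a spin glass they are of two very different kinds. To lower the ground-state energy $E_0$ it is enough to favor one spin configuration, whereas to raise it one must penalize all the good configurations at once.

Andreanov, Barbieri and Martin~\cite{ABM} observed this asymmetry numerically in the Sherrington-Kirkpatrick (SK) model~\cite{SK}. Let $e_0=E_0/N$ and let $e_0^*$ be its limit. Their data suggested that the logarithm of the probability scales as $N^{1.2}$ for $e_0<e_0^*$ and as $N^{1.5}$ for $e_0>e_0^*$, and they warned that these might be effective exponents. Later work has gone in three directions.

(1) The low-energy side is understood. Following Talagrand~\cite{Tal07}, Chen, Guionnet, Ko, Lacroix-A-Chez-Toine and Mourrat~\cite{CGKLM} proved a large deviations principle there, with speed $N$. Aronow and Lopatto~\cite{AL} proved that the rate vanishes at $e_0^*$ with the exponent $6/5$ predicted in~\cite{PR08}, and Pei~\cite{Pei} obtained the prefactor at positive temperature.

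(2) For spherical spins the high-energy side is also accessible. With pair interactions it is a question about the largest eigenvalue of a random matrix, for which the speed is $N^2$ and the exponent is $3$~\cite{BAG,DM}. Huang and Sellke~\cite{HS} proved a bound of speed $N^2$ for general spherical models without a field.

(3) For Ising spins, Parisi and Rizzo~\cite{PR10} predicted by the replica method that a deviation $\Delta$ on the high-energy side has probability $\exp[-N^2f(\Delta)]$, with $f(\Delta)$ of order $\Delta^{12/5}$. To our knowledge neither exponent has been proved. Even the speed $N^2$ is recorded in~\cite{CGKLM} as an expectation.

Here we prove both exponents in (3), at zero temperature and at every temperature below the critical one. We rely on two recent preprints, whose results are restated where they are needed. Our upper bound on the probability uses the low-energy estimates of~\cite{AL}. Our lower bound also uses the formula of~\cite{OAI} for the pressure of orthogonally invariant spin glasses.

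Section~\ref{sec:general} gives the definitions, the theorem and some general tools. Section~\ref{sec:corr} studies the spin correlation matrix of a typical sample. The upper and lower bounds on the probability are derived in Sections~\ref{sec:upper} and~\ref{sec:lower}. Section~\ref{sec:ground} passes to zero temperature and discusses universality, and Section~\ref{sec:concl} concludes.

\section{Definitions and general results}
\label{sec:general}

\subsection{The model and the theorem}

The Hamiltonian is $H=-\sum_{i<j}J_{ij}S_iS_j$, where $S_i=\pm1$ and the $J_{ij}$ are independent centered Gaussian variables of variance $1/N$. We complete $J$ into a symmetric matrix by adding independent Gaussian diagonal entries of variance $2/N$, which do not enter $H$. Then $J$ belongs to the Gaussian Orthogonal Ensemble (GOE). Equivalently, it is a standard Gaussian vector for the Euclidean norm
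\[
|M|^2=\frac N2\tr M^2
\]
on symmetric matrices. Lipschitz constants refer to this norm. We write $\|M\|$ for the operator norm, $\tau(M)=N^{-1}\tr M$, and $\lambda_1\ge\dots\ge\lambda_N$ for the eigenvalues of $J$.

At inverse temperature $\beta$, minus the free energy density is the convex function
\[
L(J)=\frac1{\beta N}\ln\sum_S e^{-\beta H(S)} .
\]
For $\beta=\infty$ we set $L=-e_0$. As $N\to\infty$, $L$ converges in probability and in mean to a constant $L^*$. Define
\[
f_-(\Delta)=\liminf_{N\to\infty}\frac{-\ln\Prob\{L\le L^*-\Delta\}}{N^2},
\qquad
f_+(\Delta)=\limsup_{N\to\infty}\frac{-\ln\Prob\{L\le L^*-\Delta\}}{N^2}.
\]
For $\beta=\infty$ the event in question is $\{e_0\ge e_0^*+\Delta\}$.

\medskip\noindent\textbf{Theorem.}
{\em For every $\beta_0>1$ there are $c,K,\Delta_0>0$ such that, for all $\beta\in[\beta_0,\infty]$ and $0<\Delta\le\Delta_0$,
\begin{equation}
\label{eq:main}
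c\,\Delta^{12/5}\le f_-(\Delta)\le f_+(\Delta)\le K\Delta^{12/5}.
\end{equation}
Moreover, for $\beta=\infty$ one has $0<f_-(\Delta)\le f_+(\Delta)<\infty$ on the whole range $0<\Delta<|e_0^*|$.}
\medskip

Until Section~\ref{sec:ground}, $\beta\ge\beta_0$ is finite and fixed. The letters $c$ and $K$ denote positive constants that may change from line to line. They depend only on $\beta_0$, unless a subscript indicates a further dependence. Terms $o(1)$ refer to $N\to\infty$ with all other parameters fixed.

\subsection{Known results on the low-energy side}

Let $\gamma(q)$ be $\beta$ times the distribution function of the Parisi measure. Aronow and Lopatto~\cite[Theorem~1.1, Section~1.2 (Step~4) and Section~7]{AL}, building on~\cite{Lop}, prove the following. There is $s_0>0$, depending only on $\beta_0$, such that for all $N$ and all $\beta\ge\beta_0$,
\begin{gather}
\label{eq:mean}
0\le L^*-\E L\le KN^{-1/2},\\
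\label{eq:laplace}
\E\, e^{sNL}\le e^{N(sL^*+Ks^6)}\qquad(0<s\le s_0),\\
\label{eq:gamma}
\int_0^1\gamma(q)\,dq=1,\qquad \int_0^r\gamma(q)\,dq\le Kr^2\qquad(0\le r\le1).
\end{gather}
Equation~\eqref{eq:laplace} combines their finite-$N$ bound on fractional moments with their fifth-order bound on the constrained Parisi minimum. The inequality in~\eqref{eq:gamma} follows from their bound $\gamma(q)\le Kq$ near $0$. We need~\eqref{eq:gamma} only in Section~\ref{sec:lower}.

\subsection{Matrix-valued functions of the disorder}
\label{sec:tools}

We give the functions $A(J)$ with values in symmetric matrices the scalar product $\E\,\tau(AB)$ and the associated norm $\|\cdot\|_2$. Let $A^{(k)}$ be the component of degree $k$ in the Hermite expansion of $A$. For complex $|z|\le1$ put
\[
\M_zA=\sum_{k\ge0} z^kA^{(k)} .
\]
For real $z$, Mehler's formula gives $\M_zA(X)=\E_Y A(zX+\sqrt{1-z^2}\,Y)$, where $Y$ is an independent GOE matrix.

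Call $A$ {\em covariant} if $A(OJO^T)=OA(J)O^T$ for all orthogonal $O$. The Haar average
\begin{equation}
\label{eq:average}
A^\circ(J)=\int O^TA(OJO^T)\,O\,dO
\end{equation}
is the orthogonal projection of $A$ on the covariant functions. Since $J\mapsto OJO^T$ is an isometry, the Hermite components of a covariant function are covariant.

Suppose now that $B$ is $2$-Lipschitz and $\E B=0$. For a unit vector $u$, Gaussian concentration gives $\Prob\{|u^TBu|>x\}\le2e^{-Nx^2/16}$. A $1/4$-net of the sphere then gives $\Prob\{\|B\|>x\}\le2\cdot9^Ne^{-Nx^2/64}$. With Jensen's inequality, we get for all $z\in[-1,1]$
\begin{equation}
\label{eq:opnorm}
\|B\|_2\le K,\qquad \E\big(\|\M_zB\|-K\big)_+\le\frac1N .
\end{equation}
Next, write two GOE matrices of correlation $z$ as
\[
J_\pm=\sqrt{(1+z)/2}\,X\pm\sqrt{(1-z)/2}\,Y
\]
with $X,Y$ independent. At fixed $X$, the difference $B(J_+)-B(J_-)$ is an odd function of $Y$ with Lipschitz constant at most $\sqrt{8(1-z)}$. The same net argument and Jensen's inequality yield
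\begin{equation}
\label{eq:stable}
\E\|B-\M_zB\|\le K\sqrt{1-z}.
\end{equation}

\section{The spin correlation matrix}
\label{sec:corr}

Let $\langle\cdot\rangle$ be the Gibbs average and let $C_{ij}(J)=\langle S_iS_j\rangle$. The matrix $C$ is positive semidefinite and $\tau(C)=1$. It gives the gradient of $L$, so that by convexity
\begin{equation}
\label{eq:convex}
L(J-M)\ge L(J)-\tfrac12\tau(CM)+\tfrac12\tau(M).
\end{equation}
We need two facts about $C$: a bound on its weight near the top of the spectrum of $J$, Eq.~\eqref{eq:edge}, and an asymptotic rotation invariance, Eq.~\eqref{eq:rotation}.

\subsection{Rank-one perturbations}

Let $\Pi$ be an orthogonal projector of rank $n$. Let $\mathcal N$ be a $1/2$-net of the unit sphere of its range, with at most $5^n$ points; take $\mathcal N=\{0\}$ if $n=0$. Then $\max_{v\in\mathcal N}(v\cdot S)^2\ge\frac12S^T\Pi S$ for every $S$. For $n\ge1$ and $0<\theta\le1$, Jensen's inequality gives
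\[
\sum_{v\in\mathcal N}e^{\beta N[L(J+\theta vv^T)-L(J)]}
=\Big\langle\sum_{v\in\mathcal N}e^{\beta\theta[(v\cdot S)^2-1]/2}\Big\rangle
\ge e^{\beta\theta N\tau(\Pi C)/4-\beta\theta/2}.
\]
Bounding the sum by $5^n$ times its largest term, we obtain
\begin{equation}
\label{eq:spike}
\max_{v\in\mathcal N}L(J+\theta vv^T)\ge L(J)+\frac\theta4\,\tau(\Pi C)-\frac{3n}N .
\end{equation}
This also holds for $n=0$. Thus a large weight in a small subspace would give a cheap way to increase $L$, which~\eqref{eq:laplace} forbids. We use this twice.

\subsection{Weight of the top eigenvectors}

{\em Fix $0<\delta\le1/2$, let $n=\lceil\delta N\rceil$, and let $\Pi_n$ project on the top $n$ eigenvectors of $J$. With probability tending to one,}
\begin{equation}
\label{eq:edge}
\tau(\Pi_nC)\le K\delta^{1/6}.
\end{equation}

To prove this, represent the GOE as
\[
J=U\,\mathrm{diag}(Y,\lambda_{n+1},\dots,\lambda_N)\,U^T,
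\qquad Y=O\,\mathrm{diag}(\lambda_1,\dots,\lambda_n)\,O^T,
\]
where $U$ and $O$ are Haar orthogonal matrices of sizes $N$ and $n$, independent of each other and of the eigenvalues. By the joint law of the GOE eigenvalues, the conditional Lebesgue density of $Y$ given $U$ and $(\lambda_j)_{j>n}$ is
\[
\pi(Y)\propto e^{-N\tr Y^2/4}\prod_{j>n}\det(Y-\lambda_j)
\qquad\text{on }\{Y\succ\lambda_{n+1}\}.
\]
Put $\theta=\delta^{2/3}$ and $y=2+2\theta$. Let $\mathcal G$ be the event
\[
\lambda_1\le2+\theta,\qquad
\frac1N\sum_{j>n}\frac1{y-\lambda_j}-\frac y2\ge-3\delta^{1/3}.
\]
Its probability tends to one. Indeed, with the sum taken over all $j$, the left side of the second inequality tends to $-\frac12\sqrt{y^2-4}\ge-\sqrt3\,\delta^{1/3}$ by the semicircle law. The omitted terms contribute at most $n/(N\theta)=\delta^{1/3}+o(1)$.

Take a unit vector $v\in\mathbb R^n$ and set $Y_t=Y+tvv^T$ for $0\le t\le\theta$. On $\mathcal G$ we have $\lambda_{n+1}\prec Y_t\preceq y$, and so
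\[
\frac d{dt}\ln\pi(Y_t)=v^T\Big[\sum_{j>n}(Y_t-\lambda_j)^{-1}-\frac N2Y_t\Big]v\ge-3N\delta^{1/3}.
\]
Hence $\pi(Y)\le e^{3N\delta}\pi(Y+\theta vv^T)$ on $\mathcal G$. Write $\tilde v=U(v,0)$. Translating $Y$, and then using~\eqref{eq:laplace} with $s=s_0\delta^{1/6}$, we find
\[
\Prob\{\mathcal G,\ L(J+\theta\tilde v\tilde v^T)\ge L^*+x\}
\le e^{3N\delta}\,\Prob\{L\ge L^*+x\}
\le e^{N(K\delta-s_0\delta^{1/6}x)}.
\]
If $x$ is a large enough constant times $\delta^{5/6}$, this tends to zero even after summing over a net of $5^n$ vectors $v$. Since $L(J)\to L^*$ in probability, Eq.~\eqref{eq:spike} shows that $\theta\,\tau(\Pi_nC)/4\le x+4\delta$ with probability tending to one. This is~\eqref{eq:edge}.

\subsection{Spreading by noise}

In the spin-glass phase $C$ has eigenvalues of order $N$. Averaging over a small change of the couplings spreads them out. This is a form of disorder chaos; see~\cite{Cha,CHL} for earlier forms.

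{\em Fix $z\in(0,1)$ and let $D=\M_zC$. For all $1\le y\le N$,}
\begin{equation}
\label{eq:spread}
\E\,\tau\big(D\,\mathbf 1_{\{D\ge y\}}\big)\le K_z\,y^{-1/5}.
\end{equation}

Write $J=zX+\sqrt t\,Y$, with $t=1-z^2$ and $X,Y$ independent GOE matrices. Then $D(X)=\E[C(J)\,|\,X]$ is positive semidefinite and $\tau(D)=1$. Its spectral projector $\Pi=\mathbf 1_{\{D(X)\ge y\}}$ therefore has rank at most $\delta N$, where $\delta=1/y$. The left side of~\eqref{eq:spread} equals $\E\,\tau(\Pi C(J))$.

Choose the net $\mathcal N$ as a measurable function of $X$, padded with zero vectors to the fixed size $\lfloor5^{\delta N}\rfloor$. At fixed $X$, adding $\theta vv^T$ to $J$ is a Gaussian shift. Its likelihood ratio has second moment at most $e^{N\theta^2/(2t)}$. By the Cauchy-Schwarz inequality and~\eqref{eq:laplace}, each member $v$ of the net satisfies
\[
\E\,e^{sNL(J+\theta vv^T)/2}\le\exp\Big[\frac N2(sL^*+Ks^6)+\frac{N\theta^2}{4t}\Big].
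\]
Summing over $v$ and applying Jensen's inequality gives
\[
\E\max_{v\in\mathcal N}L(J+\theta vv^T)\le L^*+Ks^5+\frac{2\delta\ln5}s+\frac{\theta^2}{2st}.
\]
Take $s=s_0\delta^{1/10}$ and $\theta=\delta^{3/10}$, and note that $N^{-1/2}\le\delta^{1/2}$. Equations~\eqref{eq:mean} and~\eqref{eq:spike} then give $\theta\,\E\,\tau(\Pi C)\le K_z\delta^{1/2}$, which is~\eqref{eq:spread}.

\subsection{Terms of fixed degree}

{\em For every $k\ge0$ there is a covariant function $\Gamma_k$ such that}
\begin{equation}
\label{eq:lowdeg}
\|C^{(k)}-\Gamma_k\|_2^2\le\frac{K_{k,\beta}}N .
\end{equation}

The argument combines the dominance of cycles, familiar from the high-temperature expansion~\cite{ALR}, with Chatterjee's use of the Hermite expansion at low temperature~\cite{Cha}.

Gauge symmetry, $J_{ij}\mapsto\epsilon_i\epsilon_jJ_{ij}$ with $\epsilon_i=\pm1$, shows that $C^{(0)}$ is the identity matrix. Let $k\ge1$. The diagonal of $C^{(k)}$ vanishes, and for $i\ne j$
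\begin{equation}
\label{eq:wick}
C^{(k)}_{ij}=\frac1{k!}\sum_{e_1,\dots,e_k}
\E\Big[\frac{\partial^kC_{ij}}{\partial J_{e_1}\cdots\partial J_{e_k}}\Big]
:\!J_{e_1}\cdots J_{e_k}\!:\ ,
\end{equation}
where the $e_a$ are edges and the colons denote the Wick product. Each derivative is $\beta^k$ times a joint cumulant of $k+1$ variables equal to $\pm1$. It is thus bounded by $K_{k,\beta}$.

Call a term {\em degenerate} if $i$, $j$ and the endpoints of the $e_a$ take at most $k$ distinct values. There are $O(N^k)$ degenerate terms in the whole matrix, even if loops and $i=j$ are allowed. Distinct Wick monomials are orthogonal. Each has variance $O(N^{-k})$ and occurs a bounded number of times in a given entry. Since $\|M\|_2^2=N^{-1}\sum_{ij}\E M_{ij}^2$, any matrix made of degenerate terms with bounded coefficients has $\|M\|_2^2=O(1/N)$.

By gauge symmetry, a coefficient in~\eqref{eq:wick} vanishes unless all degrees are even in the multigraph with edges $ij,e_1,\dots,e_k$. This multigraph has $k+1$ edges. If the term is not degenerate, it has at least $k+1$ vertices, and so every degree equals $2$. The edges $e_1,\dots,e_k$ then form a self-avoiding path of length $m\ge1$ from $i$ to $j$, together with cycles of lengths $l_1,\dots,l_r\ge2$, all vertex-disjoint. (A double edge is a cycle of length $2$.) By permutation symmetry, the coefficient depends only on the type $(m;l_1,\dots,l_r)$.

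Now consider the component of degree $k$ of the covariant polynomial
\[
J^m\,\tr J^{l_1}\cdots\tr J^{l_r}.
\]
This component is covariant. It is a sum of Wick monomials labelled by $k+1$ indices, two of which are $i$ and $j$. The terms with distinct indices give every graph of the type $(m;l_1,\dots,l_r)$ with the same multiplicity, and all other terms are degenerate. A bounded linear combination of these components over the finitely many types therefore differs from $C^{(k)}$ only by degenerate terms. This proves~\eqref{eq:lowdeg}.

\subsection{Asymptotic rotation invariance}

{\em For any sequence of $1$-Lipschitz functions $A=A_N$ with $\E A=0$,}
\begin{equation}
\label{eq:rotation}
\E\,\tau(CA)-\E\,\tau(CA^\circ)\longrightarrow0 .
\end{equation}

Put $B=A-A^\circ$. It is $2$-Lipschitz, centered, and orthogonal to all covariant functions. Fix $z\in(0,1)$, let $D=\M_zC$, and define for complex $|\zeta|\le1$
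\[
\phi_N(\zeta)=\E\,\tau(D\,\M_\zeta B)=\sum_{k\ge0}(z\zeta)^k\,\E\,\tau(C^{(k)}B).
\]
By~\eqref{eq:opnorm} and~\eqref{eq:lowdeg}, every Taylor coefficient of $\phi_N$ tends to zero. We cannot sum these estimates, because the constants in~\eqref{eq:lowdeg} grow too fast with $k$. Instead we bound $\phi_N$ in a complex domain, by the kind of interpolation that Stein used for diffusion semigroups~\cite{Stein}.

The eigenvalues of $D$ lie in $[0,N]$. Decompose $D=\sum_jD_j$, where $D_0=D\,\mathbf 1_{\{D<2\}}$ and $D_j=D\,\mathbf 1_{\{2^j\le D<2^{j+1}\}}$ for $1\le j\le\log_2N$. Then $\|D_j\|_2^2\le2^{j+1}$, and $\E\,\tau(D_j)\le K_z2^{-j/5}$ by~\eqref{eq:spread}.

The function $\phi_{N,j}(\zeta)=\E\,\tau(D_j\M_\zeta B)$ is analytic in the unit disk and continuous on its closure. By the Cauchy-Schwarz inequality, $|\phi_{N,j}|\le K2^{j/2}$ there. On the diameter $[-1,1]$ we have a much better bound. Since $D_j\succeq0$ and $\tau(D_j)\le1$, Eq.~\eqref{eq:opnorm} gives
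\[
|\phi_{N,j}(\zeta)|\le\E\big[\tau(D_j)\,\|\M_\zeta B\|\big]
\le K\,\E\,\tau(D_j)+\frac1N\le K_z2^{-j/5}.
\]
Let $\omega(\zeta)$ be the harmonic measure of the diameter in the half-disk containing $\zeta$, with $\omega=1$ on the diameter itself. The set $\Omega=\{|\zeta|<1:\ \omega(\zeta)>6/7\}$ is an open lens containing $(-1,1)$. In $\Omega$, the two-constants theorem gives
\[
|\phi_{N,j}(\zeta)|\le K_z\,2^{-j\omega/5}\,2^{j(1-\omega)/2}\le K_z\,2^{-j/10}.
\]
Summing over $j$ shows that $\phi_N$ is bounded in $\Omega$ uniformly in $N$. By Montel's theorem the sequence is relatively compact there. Every limit point has a vanishing Taylor series at $0$, so $\phi_N\to0$ in $\Omega$.

In particular $\phi_N(z)=\E\,\tau(C\,\M_{z^2}B)\to0$. Since $|\tau(CM)|\le\|M\|$ for all symmetric $M$, Eq.~\eqref{eq:stable} yields
\[
\limsup_{N\to\infty}|\E\,\tau(CB)|\le K\sqrt{1-z^2}.
\]
Letting $z\to1$ proves~\eqref{eq:rotation}.

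\section{Upper bound on the probability}
\label{sec:upper}

Fix $0<\Delta\le1$, and let $\mathcal C=\{J:\ L(J)\le L^*-\Delta\}$. Suppose that $a>0$ is such that
\begin{equation}
\label{eq:suppose}
\Prob(\mathcal C)\ge e^{-aN^2}
\end{equation}
along a subsequence, to which we restrict ourselves. We shall show that $\Delta\le Ka^{5/12}$, which gives the first inequality in~\eqref{eq:main}. We may assume $a\le1/16$.

\subsection{Transport of typical samples}

The set $\mathcal C$ is closed and convex. Let $T$ be the Brenier map, the gradient of a convex function that sends the Gaussian law to the same law conditioned on $\mathcal C$. Caffarelli's contraction theorem~\cite{Caf} states that this map is $1$-Lipschitz whenever the target has a log-concave density with respect to the Gaussian. Put $A(J)=J-T(J)$. Its derivative is symmetric and satisfies $0\preceq\nabla A\preceq1$ almost everywhere.

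The set $\mathcal C$ is gauge invariant and does not constrain the diagonal of $J$. The conditioned law is therefore centered, and $\E A=0$. Since $J-A(J)\in\mathcal C$ almost surely, averaging~\eqref{eq:convex} and using~\eqref{eq:rotation} gives
\begin{equation}
\label{eq:gain}
\Delta\le\tfrac12\E\,\tau(CA)+o(1)=\tfrac12\E\,\tau(CA^\circ)+o(1).
\end{equation}

To bound the size of $A$ we follow Talagrand's proof of the Gaussian transport inequality~\cite{Tal96}, keeping the Jacobian term. The change of variables formula holds almost everywhere~\cite{McC} and reads
\[
-\ln\Prob(\mathcal C)=\tfrac12|J-A|^2-\tfrac12|J|^2-\ln\det(1-\nabla A).
\]
By Gaussian integration by parts, the mean of the scalar product of $J$ and $A$ is the mean of the trace of $\nabla A$. Moreover $-r-\ln(1-r)\ge r^2/2$ for $0\le r<1$. Hence
\begin{equation}
\label{eq:cost}
\frac{N^2}4\,\E\,\tau(A^2)+\frac12\,\E\|\nabla A\|_{\rm HS}^2\le aN^2,
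\end{equation}
where HS denotes the Hilbert-Schmidt norm. By Jensen's inequality applied to~\eqref{eq:average}, $A^\circ$ also satisfies~\eqref{eq:cost}. It is centered and obeys $0\preceq\nabla A^\circ\preceq1$ as well.

\subsection{Reduction to the eigenvalues}

Almost surely the spectrum of $J$ is simple and $A^\circ$ is differentiable at $J$. Let $u_i$ be the eigenvectors of $J$. Being covariant, $A^\circ(J)$ commutes with the reflections $1-2u_iu_i^T$. Thus
\[
A^\circ(J)=\sum_i\psi_i\,u_iu_i^T .
\]
Differentiate the covariance relation along the rotations of the plane $(u_i,u_j)$. This shows that $u_iu_j^T+u_ju_i^T$ is an eigenvector of $\nabla A^\circ$, with eigenvalue
\[
r_{ij}=\frac{\psi_i-\psi_j}{\lambda_i-\lambda_j}\in[0,1].
\]
In particular $\psi_1\ge\dots\ge\psi_N$. Setting $\mathcal D=N^{-2}\sum_{i<j}r_{ij}^2$, we get from~\eqref{eq:cost}
\begin{equation}
\label{eq:dirichlet}
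\E\,\mathcal D\le2a,\qquad \E\,\frac1N\sum_i\psi_i^2\le4a .
\end{equation}

Let $\delta_k=2^{-k}$ and $n_k=\lceil\delta_kN\rceil$, and choose $m\ge2$ with $\delta_m\le\sqrt a<2\delta_m$. Since the $\psi_i$ are nonincreasing,
\begin{equation}
\label{eq:dyadic}
\tau(CA^\circ)\le\psi_{n_2}
+\sum_{k=2}^{m-1}(\psi_{n_{k+1}}-\psi_{n_k})\,\tau(\Pi_{n_k}C)
+(\psi_1-\psi_{n_m})\,\tau(\Pi_{n_m}C).
\end{equation}
By the semicircle law, the convergence $\lambda_1\to2$ and~\eqref{eq:edge}, the bounds
\[
\lambda_1-\lambda_{n_k}\le K\delta_k^{2/3},\qquad
\tau(\Pi_{n_k}C)\le K\delta_k^{1/6}\qquad(1\le k\le m)
\]
hold on an event of probability tending to one. Its complement contributes $o(1)$ to $\E\,\tau(CA^\circ)$, by~\eqref{eq:opnorm} applied to $A^\circ$. On this event we bound the three parts of~\eqref{eq:dyadic} in turn.

First, at least $N/4$ of the $\psi_i$ are no smaller than $\psi_{n_2}$. Thus $\psi_{n_2}\le2(N^{-1}\sum_i\psi_i^2)^{1/2}$.

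Second, there are at least $\delta_k^2N^2/2$ pairs with $i\le n_{k+1}$ and $n_k\le j\le n_{k-1}$. Each has $r_{ij}\ge c\,\delta_k^{-2/3}(\psi_{n_{k+1}}-\psi_{n_k})$. It follows that
\[
\psi_{n_{k+1}}-\psi_{n_k}\le K\mathcal D^{1/2}\delta_k^{-1/3},
\]
and the sum over $k$ in~\eqref{eq:dyadic} is at most $K\mathcal D^{1/2}\delta_m^{-1/6}$.

Third, $r_{ij}\le1$ gives $\psi_1-\psi_{n_m}\le K\delta_m^{2/3}$. The last term is thus at most $K\delta_m^{5/6}$.

Combining these bounds with~\eqref{eq:gain} and~\eqref{eq:dirichlet}, and letting $N\to\infty$, we arrive at
\[
\Delta\le K\big(a^{1/2}+a^{1/2}\delta_m^{-1/6}+\delta_m^{5/6}\big)\le Ka^{5/12}.
\]
This proves $f_-(\Delta)\ge c\,\Delta^{12/5}$, with $c$ independent of $\beta\ge\beta_0$.

\section{Lower bound on the probability}
\label{sec:lower}

We now exhibit samples that achieve this order. They are obtained by forcing the whole spectrum of $J$ below $2-w$. We show that this costs a rate of order $w^3$ and decreases $L$ by at least $cw^{5/4}$.

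\subsection{Orthogonally invariant couplings}

We first state the result of~\cite{OAI}. Let $h\ge0$ be a nondecreasing step function on $(0,1)$, equal to $h_i$ on $(\zeta_i,\zeta_{i+1})$, where $0=\zeta_0<\dots<\zeta_k=1$. Put $h_{-1}=0$ and $F_{k-1}=\ln\cosh$. With $g$ a standard Gaussian variable, define
\[
F_{i-1}(x)=\frac1{\zeta_i}\ln\E\exp\Big[\zeta_iF_i\big(x+g\sqrt{h_i-h_{i-1}}\big)\Big],
\]
which is read as a plain expectation for $i=0$. Set $\Psi(h)=F_{-1}(0)-h_{k-1}/2$. For a nondecreasing function $p:(0,1)\to[0,1]$, let
\[
\Sigma(p)=\sup_h\Big\{\Psi(h)+\frac12\int_0^1ph\Big\},\qquad
\chi_p(r)=\beta\int_0^1\big[1-\max(p(s),r)\big]ds .
\]
Note that $\int_0^1\chi_p=\frac\beta2(1-\int p^2)$.

Let $\mu$ be a compactly supported probability law with upper edge $b$, and let $G_\mu(y)=\int\mu(d\lambda)/(y-\lambda)$. For $\chi>0$ put $R_\mu(\chi)=y-1/\chi$, where $y>b$ solves $G_\mu(y)=\chi$; if there is no solution, take $y=b$.

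Consider matrices $M$ with Haar distributed eigenvectors and deterministic spectra. Assume that the spectral measures tend to $\mu$ and that the extreme eigenvalues tend to the edges of its support. The main theorem of~\cite{OAI} states that almost surely
\begin{equation}
\label{eq:oai}
\frac1N\ln\Big[2^{-N}\sum_Se^{\beta S^TMS/2}\Big]\longrightarrow
\mathcal F(\mu)=\inf_p\Big\{\Sigma(p)+\frac\beta2\int_0^1R_\mu(\chi_p(r))\,dr\Big\}.
\end{equation}
By conditioning, the convergence holds in probability for random spectra that are independent of the eigenvectors and satisfy the assumptions in probability. For the semicircle law $\mu_{\rm sc}$, this gives $\mathcal F(\mu_{\rm sc})=\beta L^*-\ln2$.

We also use the concavity of $\Psi$, which is proved in~\cite{OAI} and credited there to Ho. By Gaussian integration by parts, the gradient of $\Psi$ at a step function $h$ is $-\hat p/2$. Here $\hat p$ is the mean square magnetization at each level of the recursion, a nondecreasing function with values in $[0,1]$. Concavity then says that the supremum defining $\Sigma(\hat p)$ is attained at $h$.

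In this notation the Parisi formula~\cite{Tal06} reads
\[
\mathcal F(\mu_{\rm sc})=\min_p\mathcal P(p),\qquad
\mathcal P(p)=\Psi(\beta^2p)+\frac{\beta^2}4\Big(1+\int p^2\Big),
\]
where $\mathcal P$ is extended from step functions by $L^1$ continuity. The minimizer $p_*$ is the quantile function of the Parisi measure. Writing $\chi_*=\chi_{p_*}$, we have $\chi_*(r)=\int_r^1\gamma$, so that by~\eqref{eq:gamma}
\begin{equation}
\label{eq:chi}
0\le1-\chi_*(r)\le Kr^2 .
\end{equation}

We want to use $p_*$ as a trial function in~\eqref{eq:oai}, and for this we must bound $\Sigma(p_*)$. Take step functions $p_n\to p_*$, and let $\hat p_n$ correspond to $h=\beta^2p_n$. For the semicircle law, $R(\chi)$ equals $\chi$ when $\chi\le1$ and $2-1/\chi$ otherwise, so $R(\chi)\le\chi$. Therefore
\[
\mathcal F(\mu_{\rm sc})\le\Sigma(\hat p_n)+\frac{\beta^2}4\Big(1-\int\hat p_n^2\Big)
=\mathcal P(p_n)-\frac{\beta^2}4\int(p_n-\hat p_n)^2 .
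\]
Since $\mathcal P(p_n)\to\mathcal F(\mu_{\rm sc})$, this forces $\hat p_n\to p_*$ in $L^2$. The function $\Sigma$ is lower semicontinuous, being a supremum of continuous affine functions. Hence $\Sigma(p_*)+\frac\beta2\int\chi_*\le\mathcal F(\mu_{\rm sc})$. Inserting $p_*$ in~\eqref{eq:oai} now gives, for every $\mu$,
\begin{equation}
\label{eq:compare}
\frac{\mathcal F(\mu)+\ln2}\beta\le L^*+\frac12\int_0^1\big[R_\mu(\chi_*(r))-\chi_*(r)\big]dr .
\end{equation}

\subsection{A wall in the spectrum}

Let $w>0$ be small and let $b=2-w$. We use the large deviations principle for the GOE spectrum~\cite{BAG} and the solution of the corresponding problem with a wall~\cite{DM}. They give
\begin{equation}
\label{eq:wall}
\lim_{N\to\infty}\frac{-\ln\Prob\{\lambda_1\le b\}}{N^2}=\frac{w^3}{24}+O(w^4).
\end{equation}
Conditionally on $\lambda_1\le b$, the spectral measure converges in probability to the law $\mu$ on $[b_-,b]$ with
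\[
G_\mu(y)=\frac12\Big[y-(y-u)\sqrt{\frac{y-b_-}{y-b}}\Big],\qquad
b=\frac{3u}2-\frac2u,\qquad b_-=-\frac u2-\frac2u .
\]
Here $u=2-w/2+O(w^2)$, and $G_\mu$ maps $(b,\infty)$ onto $(0,\infty)$. Expanding the square shows that
\begin{equation}
\label{eq:loop}
G_\mu(y)^2-yG_\mu(y)+1=\frac\eta{y-b},\qquad
\eta=\frac{(4-u^2)^2}{8u}=\frac{w^2}4+O(w^3).
\end{equation}
Letting $y\to\infty$, we see that $\mu$ has mean $-\eta$.

If $G_\mu(y)=\chi$, Eq.~\eqref{eq:loop} becomes
\[
R_\mu(\chi)=y-\frac1\chi=\chi-\frac\eta{\chi(y-b)} .
\]
In particular $y\le\chi+1/\chi$, which means $\chi(y-b)\le(1-\chi)^2+w\chi$. For $0<\chi\le1$ we deduce
\begin{equation}
\label{eq:Rwall}
R_\mu(\chi)-\chi\le-\frac\eta{(1-\chi)^2+w}.
\end{equation}

Now condition $J$ on $\lambda_1\le b$. Its eigenvectors remain Haar distributed and independent of the spectrum. For large $K$, the event $\tau(J^2)>K$ has unconditional probability at most $e^{-N^2}$, which is negligible in view of~\eqref{eq:wall}. Hence $\tau(J)\to-\eta$ in conditional probability.

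Raise to $b_-$ any eigenvalue that lies below $b_-$. This produces a matrix $M\succeq J$ to which~\eqref{eq:oai} applies. Since $-H(S)=\frac12S^TJS-\frac12\tr J$, we have
\[
L(J)\le\frac{\mathcal F(\mu)+\ln2}\beta+\frac\eta2+o(1)
\]
in conditional probability. By~\eqref{eq:chi}, \eqref{eq:compare} and~\eqref{eq:Rwall}, the right side is at most
\[
L^*-\frac\eta2\int_0^1\frac{dr}{Kr^4+w}+\frac\eta2+o(1).
\]
The range $r\le w^{1/4}$ contributes at least $cw^{-3/4}$ to the integral. So if $w$ is below a threshold depending only on $\beta_0$, then $L\le L^*-cw^{5/4}$ with conditional probability tending to one. Choosing $w$ with $cw^{5/4}=\Delta$ in~\eqref{eq:wall} gives $f_+(\Delta)\le K\Delta^{12/5}$ for small $\Delta$. This completes the proof of~\eqref{eq:main} for finite $\beta$.

\section{Ground-state energies}
\label{sec:ground}

\subsection{The zero-temperature limit}

We now show $\beta$ as a subscript. For every sample, $L_\infty\le L_\beta\le L_\infty+\varepsilon$ with $\varepsilon=\ln2/\beta$, and the limits satisfy the same inequalities. Thus
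\[
\{L_\beta\le L_\beta^*-\Delta-\varepsilon\}\subset\{e_0\ge e_0^*+\Delta\}
\subset\{L_\beta\le L_\beta^*-\Delta+\varepsilon\}.
\]
The constants in~\eqref{eq:main} do not depend on $\beta\ge\beta_0$. After halving $\Delta_0$, we may therefore let $\beta\to\infty$ and obtain~\eqref{eq:main} for the ground state.

Since $f_-$ is nondecreasing, it is positive for all $\Delta>0$. To see that $f_+$ is finite when $\Delta<|e_0^*|$, take $0<\vartheta<1-\Delta/|e_0^*|$. The set of couplings with $\vartheta e_0\ge e_0^*+\Delta$ has probability tending to one. Since $e_0$ is homogeneous in $J$, shrinking this set by the factor $\vartheta$ gives $\{e_0\ge e_0^*+\Delta\}$. The shrinking multiplies its Gaussian measure by at least $\vartheta^{N(N-1)/2}$. Hence
\[
f_+(\Delta)\le-\tfrac12\ln\big(1-\Delta/|e_0^*|\big),
\]
and the Theorem is proved.

\subsection{Other distributions of the couplings}

It was suggested in~\cite{ABM} that, in the SK model, large deviations with $E_0=O(N)$ do not depend on the distribution of the couplings. The Theorem shows that the rate on the high-energy side does depend on it.

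Let $J_{ij}=\pm(\rho N)^{-1/2}$ with probability $\rho/2$ each, and $J_{ij}=0$ otherwise. The limit $e_0^*$ is the same as for Gaussian couplings~\cite{CH}. With probability $(1-\rho)^{N(N-1)/2}$ all couplings vanish, and then $e_0=0$. For any fixed $0<\Delta<|e_0^*|$, the rate of this model is thus at most $-\frac12\ln(1-\rho)$. For small $\rho$ this is strictly less than the Gaussian rate $f_-(\Delta)$, which we have shown to be positive.

\section{Conclusions}
\label{sec:concl}

The ground-state energy of the Gaussian SK model has large deviations of speed $N$ and exponent $6/5$ on the low-energy side~\cite{CGKLM,AL}. We have shown that on the high-energy side the speed is $N^2$ and the exponent is $12/5$, as predicted in~\cite{PR10}. The scaling $N^{1.5}$ seen in~\cite{ABM} is therefore a finite-size effect. The exponent also differs from the value $3$ of the spherical approximation, although in both models the correct order is reached by pushing back the edge of the spectrum.

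Several questions remain open.
(1) Are $f_-$ and $f_+$ equal, and does $\Delta^{-12/5}f_\pm(\Delta)$ converge as $\Delta\to0$? Our upper bound linearizes $L$ at a typical sample and loses a constant factor.
(2) Is the exact rate obtained by minimizing the GOE spectral rate function under a constraint on~\eqref{eq:oai}? A natural route would be to extend~\eqref{eq:rotation} to other orthogonally invariant ensembles.
(3) The rate itself depends on the distribution of the couplings, but is the exponent $12/5$ universal?

\begin{thebibliography}{99}

\bibitem{ABM} A.~Andreanov, F.~Barbieri, O.C.~Martin, Large deviations in spin-glass ground-state energies, Eur. Phys. J. B \textbf{41}, 365 (2004).

\bibitem{SK} D.~Sherrington, S.~Kirkpatrick, Phys. Rev. Lett. \textbf{35}, 1792 (1975).

\bibitem{Tal07} M.~Talagrand, Large deviations, Guerra's and A.S.S. schemes, and the Parisi hypothesis, J. Stat. Phys. \textbf{126}, 837 (2007).

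\bibitem{CGKLM} H.-B.~Chen, A.~Guionnet, J.~Ko, B.~Lacroix-A-Chez-Toine, J.-C.~Mourrat, One-sided large deviations for the ground-state energy of spin glasses, arXiv:2603.06368.

\bibitem{AL} P.M.~Aronow, P.~Lopatto, Quantitative Parisi formulas and fluctuations in the Sherrington-Kirkpatrick model, arXiv:2609.09103.

\bibitem{PR08} G.~Parisi, T.~Rizzo, Large deviations in the free energy of mean-field spin glasses, Phys. Rev. Lett. \textbf{101}, 117205 (2008).

\bibitem{Pei} Y.R.~Pei, Upper deviations of the Sherrington-Kirkpatrick free energy: the fifth-order law and the onset of constrained Parisi measures, arXiv:2610.06480.

\bibitem{BAG} G.~Ben Arous, A.~Guionnet, Probab. Theory Relat. Fields \textbf{108}, 517 (1997).

\bibitem{DM} D.S.~Dean, S.N.~Majumdar, Phys. Rev. E \textbf{77}, 041108 (2008).

\bibitem{HS} B.~Huang, M.~Sellke, A constructive proof of the spherical Parisi formula, arXiv:2311.15495.

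\bibitem{PR10} G.~Parisi, T.~Rizzo, Universality and deviations in disordered systems, Phys. Rev. B \textbf{81}, 094201 (2010).

\bibitem{OAI} OpenAI, All-temperature pressure for orthogonally invariant Ising spin glasses, preprint (25 September 2026), github.com/openai/math.

\bibitem{Lop} P.~Lopatto, Full replica symmetry breaking in the Sherrington-Kirkpatrick model, arXiv:2607.11756.

\bibitem{Cha} S.~Chatterjee, Disorder chaos and multiple valleys in spin glasses, arXiv:0907.3381.

\bibitem{CHL} W.-K.~Chen, M.~Handschy, G.~Lerman, On the energy landscape of the mixed even $p$-spin model, Probab. Theory Relat. Fields \textbf{171}, 53 (2018).

\bibitem{ALR} M.~Aizenman, J.L.~Lebowitz, D.~Ruelle, Commun. Math. Phys. \textbf{112}, 3 (1987).

\bibitem{Stein} E.M.~Stein, {\em Topics in Harmonic Analysis Related to the Littlewood-Paley Theory} (Princeton University Press, 1970).

\bibitem{Caf} L.A.~Caffarelli, Commun. Math. Phys. \textbf{214}, 547 (2000); erratum \textbf{225}, 449 (2002).

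\bibitem{Tal96} M.~Talagrand, Geom. Funct. Anal. \textbf{6}, 587 (1996).

\bibitem{McC} R.J.~McCann, Adv. Math. \textbf{128}, 153 (1997).

\bibitem{Tal06} M.~Talagrand, The Parisi formula, Ann. Math. \textbf{163}, 221 (2006).

\bibitem{CH} P.~Carmona, Y.~Hu, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{42}, 215 (2006).

\end{thebibliography}
\end{document}
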